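# Uniformly bounded continuation of all tempered series of a semisimple Lie group

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a semisimple Lie group $G$ with finite center, we study the representations induced from a discrete series representation of a parabolic subgroup $P=MAN$. The main result is that all of them can be realized as uniformly bounded Hilbert space representations, for all parameters in a tube around the unitary axis whose width depends only on $G$. This extends the analytic continuation of Kunze and Stein to every tempered series of every such group. Consequently, there is a $p>2$ such that every irreducible admissible representation with $L^p$ matrix coefficients is uniformly bounded. For maximal $P$ the Hilbert norm is an explicit fractional Sobolev norm on the group $\bar NM$.

## Introduction

A parabolically induced representation is unitary when its inducing data are. If the continuous parameter leaves the imaginary axis, one can ask whether some other Hilbert norm is invariant, and whether some other Hilbert norm is invariant up to a bounded factor. The first question leads to the complementary series. The second is the problem of *uniformly bounded analytic continuation*, taken up by Kunze and Stein [KS60, KS61, Ste70]. It was their motive for studying the standard intertwining operators [KS67].

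In real rank one, Cowling [Cow82] treated both questions by analysis on the nilpotent group $\bar N$. Frahm, Weiske and Zhang [FWZ22] extended his computation of the invariant Hermitian form to the Heisenberg parabolic subgroups of all Hermitian groups. Here we study the second question in arbitrary rank, again in the non-compact picture. We treat all semisimple groups and all series occurring in the Plancherel formula.

### Statement of the results

Let $G$ be a connected semisimple Lie group with finite center, and let $K$ be a maximal compact subgroup. We call an admissible $(\mathfrak g,K)$-module *uniformly bounded* if it is the space of $K$-finite vectors of a strongly continuous Hilbert space representation $R$ with $\sup_{g\in G}\|R(g)\|<\infty$.

For a parabolic subgroup $P=MAN$, a discrete series representation $\tau$ of $M$ and $\nu\in(\mathfrak a^{\mathbb C})^*$, let
$$I(\tau,\nu)=\operatorname{Ind}_P^G(\tau\otimes e^\nu\otimes1)$$
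be the normalized induced representation. Let $\alpha_1,\dots,\alpha_r$ be the simple roots of $\mathfrak a$ in $\mathfrak n$.

**Theorem A** (see Section 4.1). *There is an $\varepsilon>0$, depending only on $G$, with the following property. For all $P$ and $\tau$ as above and all*
$$\lambda=\sum_i x_i\alpha_i\in\mathfrak a^*,\qquad \sum_i|x_i|<\varepsilon,$$
*the representation $I(\tau,\nu)$ is uniformly bounded whenever $\operatorname{Re}\nu=\lambda$.*

*Moreover, for $\mu\in\mathfrak a^*$ the representations $I(\tau,z\lambda+i\mu)$, $|\operatorname{Re}z|<1$, can be realized on a single Hilbert space by operators $R_z(g)$ which are holomorphic in $z$ and unitary for imaginary $z$. The bound $\sup_g\|R_z(g)\|$ grows at most polynomially in $z$ and $\mu$.*

With the Langlands classification, this gives a statement that does not refer to induction.

**Theorem B** (see Section 4.2). *There is a $p_G>2$ such that every irreducible admissible representation of $G$ whose $K$-finite matrix coefficients lie in $L^p(G)$, for some $2\le p<p_G$, is uniformly bounded.*

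Both theorems are deduced from the case of a maximal parabolic subgroup. To see the difficulty there, consider the Heisenberg parabolic subgroup of a Hermitian group, where $\bar N\simeq V_1\times\mathbb R$. In rank one the Knapp–Stein kernel is a power of $t^2+|v|^4$, and the associated Sobolev norm makes the representation uniformly bounded. In higher rank $M$ is non-compact and preserves no homogeneous norm on $\bar N$. The invariant polynomial $t^2-\Omega(v)$ studied in [FWZ22] vanishes on a cone.

We use all $M$-conjugates of a homogeneous norm at once, and weight them by a matrix coefficient of $\tau$. Let $P$ be maximal. Normalize $H\in\mathfrak a$ so that the smallest eigenvalue of $\operatorname{ad}H$ on $\mathfrak n$ is $1$, and identify $\nu$ with $\nu(H)$. Let $\|m\|$ be the larger of the norms of $\operatorname{Ad}(m^{\pm1})$ on the corresponding eigenspace. Put
$$s(\tau)=\sup\Big\{s\ge0:\int_M|\langle v,\tau(m)w\rangle|^2\|m\|^{2s}\,dm<\infty\ \text{ for all $(K\cap M)$-finite }v,w\Big\}.$$
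This number is bounded below by a positive constant independent of $\tau$ (Lemma A.1).

**Theorem C** (see Theorem 3.1). *If $P$ is maximal, then $I(\tau,\nu)$ is uniformly bounded for $|\operatorname{Re}\nu|<\min(\frac12,s(\tau))$. For $\operatorname{Re}\nu=-s<0$, a Hilbert norm with this property is given by*
$$\int_M\int_{\bar N}\int_{\bar N}\frac{|\langle f(xy)-f(x),\tau(m)w\rangle|^2}{|m^{-1}ym|^{2\rho+2s}}\,dy\,dx\,dm .$$
*Here $w\ne0$ is $(K\cap M)$-finite and $|\cdot|$ is a homogeneous norm on $\bar N$.*

The constant $\frac12$ cannot be increased in general. For $\mathrm{SL}(2,\mathbb R)$ it equals $\rho$, and beyond $\rho$ the spherical functions are unbounded.

We do not determine the largest tube for a given $G$, and for $r>1$ we obtain holomorphic dependence only along complex lines. The degenerate series of [FWZ22] is not covered when $M$ is non-compact, since the trivial representation of $M$ is then not square integrable.

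### Relation to other work

The first non-unitarizable uniformly bounded representations were found by Ehrenpreis and Mautner [EM55]. Kunze and Stein continued the principal series of $\mathrm{SL}(2,\mathbb R)$ and of the complex classical groups [KS60, KS61, KS73]. Groups of rank one were treated by Sally [Sal66], Lipsman [Lip69], Wilson [Wil72], Lohoué [Loh81], Cowling [Cow82] and Stanke [Sta85]; see also [ACD04]. Cowling's proof of the Kunze–Stein convolution theorem in general rank [Cow78] uses representations on Banach spaces instead. These Hilbert space constructions concern finite-dimensional inducing representations. We know of no earlier one that applies to general $G$ and to discrete series of a non-compact $M$.

Several ingredients of our proof have rank one ancestors. Multiplier estimates on Sobolev spaces are central to [Loh81, ACD04], and difference norms were used for hyperbolic groups by Boucher and Špakula [BŠ23]. Our norm was suggested by the construction of Pytlik and Szwarc on trees [PS86]. Lemma 2.1 is a fractional Hardy inequality of a known type (compare [DV13]), and Lemma 1.1 is a form of Stein's interpolation theorem. The new points are the passage from $\bar N$ to $\bar NM$ and the estimate of Proposition 3.2.

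### Notation

- $\theta$ is the Cartan involution and $\bar N=\theta N$.
- $\mathfrak g$ carries an inner product $(\cdot,\cdot)$ with $\operatorname{Ad}(g)^*=\operatorname{Ad}(\theta g)^{-1}$.
- $V$ is the space of $K$-finite vectors in the compact picture, and $\mathcal C(\tau)\subseteq\mathfrak a^*$ is defined in Section 1.1.
- $S=\bar NM$, the measure $\kappa$ and the function $\varpi$ are defined in Sections 1.2 and 1.3.
- $C$ denotes a constant that may change from line to line. It never depends on the group element $g$, on the function being estimated, or on $\operatorname{Im}\nu$.

## 1. Preliminaries

In Sections 1–3 we allow $G$ to be any reductive group in Harish-Chandra's class with compact center. This class contains the groups $M$ of all parabolic subgroups of its members.

### 1.1. Induced representations

The group $G$ acts by left translation $\pi_\nu$ on functions $f:G\to\mathcal H_\tau$ satisfying
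$$f(gman)=a^{-\nu-\rho}\tau(m)^{-1}f(g).$$
Restriction to $K$ realizes all $\pi_\nu$ on one Hilbert space $\mathcal H\subseteq L^2(K,\mathcal H_\tau)$. The action of $K$, and hence the space $V$ of $K$-finite vectors, is independent of $\nu$. We have $\pi_\nu(g)^*=\pi_{-\bar\nu}(g^{-1})$. For a finite set $\Gamma$ of $K$-types, $\Pi_\Gamma$ denotes the corresponding projection, which has finite rank.

Let $\mathcal C(\tau)$ be the set of $\lambda\in\mathfrak a^*$ for which there are a positive definite $K$-equivariant operator $T:V\to V$ and constants $C,d$ such that
$$|\langle\pi_\nu(g)T^{-1}v,Tv'\rangle|\le C(1+|\nu|)^d\,\|v\|\,\|v'\| \tag{1.1}$$
for all $g\in G$, all $v,v'\in V$ and all $\nu$ with $\operatorname{Re}\nu=\lambda$. Clearly $0\in\mathcal C(\tau)$.

**Lemma 1.1.**

1. *If $\operatorname{Re}\nu\in\mathcal C(\tau)$, then $I(\tau,\nu)$ is uniformly bounded.*
2. *The set $\mathcal C(\tau)$ is symmetric and convex.*
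3. *If $\lambda\in\mathcal C(\tau)$, then $R_z(g)=T^z\pi_{z\lambda+i\mu}(g)T^{-z}$, $|\operatorname{Re}z|<1$, defines a family on $\mathcal H$ with the properties stated in Theorem A.*

*Proof.* Ad (1): By (1.1) there are uniformly bounded operators $R(g)$ on $\mathcal H$ with
$$\Pi_\Gamma R(g)\Pi_{\Gamma'}=T\Pi_\Gamma\pi_\nu(g)\Pi_{\Gamma'}T^{-1}.$$
Letting $\Gamma''$ exhaust $\widehat K$ in $\Pi_\Gamma R(g)\Pi_{\Gamma''}R(h)\Pi_{\Gamma'}$ gives $R(g)R(h)=R(gh)$. The representation $R$ is weakly continuous, hence strongly continuous. Differentiating matrix coefficients shows that $T$ is an isomorphism of the underlying $(\mathfrak g,K)$-modules. This argument works for any invertible $K$-equivariant $T$.

Ad (2): Taking adjoints shows that $T^{-1}$ works for $-\lambda$. Suppose $T_0,T_1$ work for $\lambda_0,\lambda_1$. Put $U=(T_0^{-1}T_1^2T_0^{-1})^{1/2}$, so that $\|UT_0v\|=\|T_1v\|$. Fix $g$, and consider the matrix coefficient of
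$$U^zT_0\,\pi_{(1-z)\lambda_0+z\lambda_1+i\mu}(g)\,T_0^{-1}U^{-z}$$
between two unit vectors of $V$. It is entire in $z$ and bounded on the strip $0\le\operatorname{Re}z\le1$. On both boundary lines it is at most $C(1+|\mu|)^d|1+z|^d$. Divide by $(1+z)^d$ and apply the three lines theorem. The same bound then holds on the whole strip. Hence for $0<x<1$ the operator $|U^xT_0|$ works for $(1-x)\lambda_0+x\lambda_1$.

Ad (3): Apply the last estimate with $(\lambda_0,T_0)=(0,1)$ and $(\lambda_1,T_1)=(\pm\lambda,T^{\pm1})$, and use the proof of (1). Holomorphy follows from local boundedness and the holomorphy of the $K$-finite matrix coefficients. ∎

Let $P'=M'A'N'$ contain $P$. Then $P\cap M'$ is a parabolic subgroup of $M'$ with the same $M$, and $\mathfrak a=(\mathfrak a\cap\mathfrak m')\oplus\mathfrak a'$.

**Lemma 1.2.** *If $\lambda\in\mathfrak a^*$ vanishes on $\mathfrak a'$, and its restriction to $\mathfrak a\cap\mathfrak m'$ lies in the set $\mathcal C(\tau)$ formed for $M'$, then $\lambda\in\mathcal C(\tau)$.*

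*Proof.* Let $\operatorname{Re}\nu=\lambda$, and let $T'$ and $R'$ be the operator and the representation of $M'$ from Lemma 1.1. The character $e^\nu$ of $A'$ is unitary. In the compact picture of $\operatorname{Ind}_{P'}^G(R'\otimes e^\nu\otimes1)$, an element $g$ therefore acts by an isometric change of variables on $K$, followed pointwise by operators $R'(m')$. Its norm is at most $\sup_{m'}\|R'(m')\|$. By induction in stages this is (1.1), with $T$ the pointwise action of $T'$. ∎

### 1.2. Maximal parabolic subgroups

From now until the end of Section 3, $P$ is maximal. We have the $\operatorname{ad}H$-grading $\mathfrak n=\bigoplus_{j\ge1}\mathfrak n_j$, and $\mathfrak n_1$ generates $\mathfrak n$. Put $\bar{\mathfrak n}_j=\theta\mathfrak n_j$ and $a_t=\exp tH$. Note that $2\rho=\sum_jj\dim\mathfrak n_j\ge1$.

Let $|\cdot|$ be the Carnot–Carathéodory distance from the identity on $N$ and on $\bar N$, defined by the inner products on $\mathfrak n_1$ and $\bar{\mathfrak n}_1$. It is symmetric and subadditive. For $n\in N$, $y\in\bar N$ and $m\in M$ we have
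$$|a_tna_{-t}|=e^t|n|,\quad |a_tya_{-t}|=e^{-t}|y|,\quad |mnm^{-1}|\le\|m\||n|,\quad |mym^{-1}|\le\|m\||y|.$$
The ball $B(r)=\{y\in\bar N:|y|<r\}$ has measure $r^{2\rho}|B(1)|$.

Fix $0<s<\frac12$ and put $d\kappa(y)=|y|^{-2\rho-2s}dy$. Then
$$\int_{|y|>r}d\kappa(y)=Cr^{-2s},\qquad\int_{|y|\le r}|y|^2\,d\kappa(y)=Cr^{2-2s}.\tag{1.2}$$
The group $S=\bar NM$ is unimodular. Its Haar measure is $dy\,dm$ in both coordinate systems $ym$ and $my$.

### 1.3. The Gauss decomposition

For $g=\bar nman$ in the open cell $\bar NMAN$, which is dense and of full measure, put $\varpi(g)=|n|$. Put $\varpi=\infty$ elsewhere. Then $\varpi$ is left $\bar NMA$-invariant, and $\varpi(gm)\le\|m\|\varpi(g)$.

We recall that if $gy=y'ma_tn$ with $y,y'\in\bar N$, then the map $y\mapsto y'$ is injective and $dy'=e^{-2\rho t}dy$.

**Lemma 1.3.** *There is a $c>0$ such that for $n\in N$ and $y\in\bar N$ with $|n||y|\le c$ we have $ny=y'\exp(Z)a_{t}n'$, where $y'\in\bar N$, $Z\in\mathfrak m$, $n'\in N$ and*
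$$\tfrac12|y|\le|y'|\le2|y|,\qquad\tfrac12|n|\le|n'|\le2|n|,\qquad\|Z\|+|t|\le C|n||y|\le1 .$$

*Proof.* We may assume $n,y\ne1$. Conjugation by $A$ preserves $|n||y|$, $|y'|/|y|$, $|n'|/|n|$, $Z$ and $t$.

First normalize $|y|=1$. Then $|n|\le c$ and $\|\log n\|\le C|n|$. The decomposition is smooth near the compact set $\{n=1,\ |y|=1\}$, on which $y'=y$, $Z=0$ and $t=0$. This gives the claims on $y'$, $Z$ and $t$ for small $c$. The claim on $n'$ follows in the same way by normalizing $|n|=1$. ∎

In particular,
$$\varpi(g)|y|\le c\quad\Longrightarrow\quad\tfrac12\varpi(g)\le\varpi(gy)\le2\varpi(g).\tag{1.3}$$
Applying (1.3) to the pair $(gy,y^{-1})$ and taking the contrapositive gives
$$\varpi(g)|y|>c/2\quad\Longrightarrow\quad\varpi(gy)|y|>c/4.\tag{1.4}$$

## 2. A Hardy inequality

We prove a Hardy inequality for the weights $y\mapsto\varpi(hy)$, with a constant independent of $h\in G$. This independence is the source of uniform boundedness.

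### 2.1. Thin weights

We call a measurable function $W:\bar N\to[0,\infty]$ *thin with constant $b$* if
$$|\{y\in xB(r):W(y)>u\}|\le\frac{b}{ru}\,|B(r)|\qquad(x\in\bar N,\ r,u>0).$$
Such a function is finite almost everywhere.

**Lemma 2.1.** *Let $W$ be thin with constant $b$, and let $\varphi\in L^q(\bar N)$ for some $1\le q<\infty$. Then*
$$\int_{\bar N}|\varphi|^2W^{2s}\,dy\le C\int_{\bar N}\int_{\bar N}|\varphi(xy)-\varphi(x)|^2\,d\kappa(y)\,dx,$$
*where $C$ depends only on $\bar N$, $b$ and $s$.*

*Proof.* For $j\in\mathbb Z$ let $B_j=B(2^{-j})$. Let $\varphi_j(y)$ be the mean of $\varphi$ over $yB_j$, and put
$$o_j(x)^2=\frac1{|B_j|}\int_{B_j}|\varphi(xy)-\varphi(x)|^2dy .$$
Summing a geometric series shows that $\sum_j2^{2js}\|o_j\|_2^2$ is at most a constant times the double integral in the statement.

Since $\varphi\in L^q$, we have $\varphi_j(y)\to0$ as $j\to-\infty$. Hence for every $k$,
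$$|\varphi|\le o_k+\sum_{j<k}|\varphi_{j+1}-\varphi_j| .$$
For $x\in yB_j$ we have $yB_j\subseteq xB_{j-1}$. The Cauchy–Schwarz inequality therefore gives
$$|\varphi_{j+1}(y)-\varphi_j(y)|^2\le\frac C{|B_j|}\int_{yB_j}o_{j-1}(x)^2dx .$$
Integrate this over $E_k=\{2^k<W\le2^{k+1}\}$. Thinness gives $|E_k\cap xB_j|\le b\,2^{j-k}|B_j|$, so
$$\|\varphi_{j+1}-\varphi_j\|_{L^2(E_k)}^2\le C2^{j-k}\|o_{j-1}\|_2^2 .$$
It follows that
$$2^{ks}\|\varphi\|_{L^2(E_k)}\le C\sum_{j\le k}2^{-(k-j)(\frac12-s)}\,2^{js}\|o_j\|_2 .$$
Since $s<\frac12$, Young's inequality on $\ell^2(\mathbb Z)$ completes the proof. ∎

### 2.2. Logarithmic derivatives of polynomials

Let $\xi$ be a unit vector in the line $\bigwedge^{\dim\mathfrak n}\mathfrak n\subseteq\bigwedge^{\dim\mathfrak n}\mathfrak g$. Then $\operatorname{Ad}(ma_tn)\xi=\pm e^{2\rho t}\xi$. Define
$$\Delta(g)=(\operatorname{Ad}(g)\xi,\xi),\qquad\Theta(g)=\|\operatorname{Ad}(g)\xi\|^2 .$$
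Both functions transform by a character under right translation by $P$. As $h\bar NP$ is dense in $G$, neither vanishes identically on a coset $h\bar N$. The function $\Delta$ also transforms by a character under left translation by $\bar NMA$, and it equals $1$ on $N$ and on $\bar N$.

Let $X_1,\dots,X_l$ be an orthonormal basis of $\bar{\mathfrak n}_1$, viewed as left-invariant vector fields. For a word $I=(i_1,\dots,i_k)$ put $X_I=X_{i_1}\cdots X_{i_k}$ and $|I|=k$.

Each $p\in\{\Delta,\Theta\}$ is a matrix coefficient of a finite-dimensional representation, and each $X_i$ lowers the $H$-weight by one. So there is a $d$ with $X_Ip=0$ for $|I|>d$. Put
$$W_p(g)=\max_{1\le|I|\le d}\left|\frac{X_Ip(g)}{p(g)}\right|^{1/|I|},$$
with $W_p=\infty$ where $p=0$.

The component of $\log y$ in $\bar{\mathfrak n}_j$ is a combination of the $X_I$ with $|I|=j$, with coefficients $O(|y|^j)$. Expanding the exponential gives
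$$|p(gy)-p(g)|\le C|p(g)|\sum_{k=1}^d\big(W_p(g)|y|\big)^k\qquad(p(g)\neq0).\tag{2.1}$$

**Lemma 2.2.** *For $p\in\{\Delta,\Theta\}$, the function $y\mapsto W_p(hy)$ is thin, with a constant independent of $h\in G$.*

*Proof.* Consider those polynomials $q(y)=X_Jp(hy)$, $0\le|J|\le d$, which are not identically zero. They are non-zero almost everywhere. On $h\bar N$, each quotient $X_Ip/p$ is either zero or a telescoping product of $|I|$ quotients $X_iq/q$. Hence $W_p(hy)\le\max_{i,q}|X_iq(y)/q(y)|$ almost everywhere.

It thus suffices to estimate $E=\{q\neq0,\ |X_iq/q|>u\}$. Along a line $t\mapsto y\exp tX_i$, the function $q$ is a polynomial of degree at most $d$. Its logarithmic derivative can exceed $u$ in modulus only within distance $d/u$ of one of its complex roots. So each line meets $E$ in a set of length at most $2d^2/u$. By right invariance of Haar measure,
$$r\,|E\cap xB(r)|\le\int_{xB(2r)}\int_0^r\mathbf 1_E(y\exp tX_i)\,dt\,dy\le\frac{2d^2}{u}|B(2r)| .\qquad∎$$

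**Lemma 2.3.** *On the open cell, $\varpi\le CW_\Delta$.*

*Proof.* Both functions are left $\bar NMA$-invariant, so we compare them on $N$. There both are continuous, and both are multiplied by $e^t$ under conjugation by $a_t$. By compactness of $\{|n|=1\}$, it suffices to show that $W_\Delta(n)=0$ implies $n=1$.

If $W_\Delta(n)=0$, then (2.1) gives $\Delta(ny)=1=\Delta(y)$ for all $y\in\bar N$. By right $P$-equivariance and density, $\Delta(ng)=\Delta(g)$ for all $g\in G$. Thus the vector $\operatorname{Ad}(\theta n^{-1})\xi-\xi$ is orthogonal to the span of $\operatorname{Ad}(G)\xi$. It also lies in that span, so it is zero. Hence $\theta n$ normalizes $\mathfrak n$, and $\theta n\in P\cap\bar N=\{1\}$. ∎

## 3. The uniformly bounded norm

Fix a non-zero $(K\cap M)$-finite vector $w\in\mathcal H_\tau$, and let $\operatorname{Re}\nu=-s$. To a smooth vector $f$ of $I(\tau,\nu)$ we attach the scalar function $F(g)=\langle f(g),w\rangle$. It satisfies
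$$F(gm)=\langle f(g),\tau(m)w\rangle,\qquad F(ga_tn)=e^{-(\nu+\rho)t}F(g).$$
We define
$$\mathcal E(F)=\int_S\int_{\bar N}|F(xy)-F(x)|^2\,d\kappa(y)\,dx\in[0,\infty].$$
After conjugating $y$ by $m$, this is the integral in Theorem C. Changing the homogeneous norm changes it by a bounded factor. The goal of this section is the following result.

**Theorem 3.1.** *Let $0<s<\min(\frac12,s(\tau))$. Then $\mathcal E^{1/2}$ is a finite Hilbert norm on the span of the $G$-translates of $V$, and $G$ acts uniformly boundedly for this norm. Moreover, $\pm s\in\mathcal C(\tau)$.*

We begin with two observations. First, $f$ is bounded on $K$, so $|F|$ is bounded by a multiple of $\Theta^{-(\rho-s)/4\rho}$. The function $\Theta^{-1/2}$ is integrable on $\bar N$, being the density of the $K$-invariant measure on $G/P$. Since $\Theta(my)=\Theta(mym^{-1})$ and $s<\rho$, each function $y\mapsto F(my)$ lies in $L^q(\bar N)$ with $q=2\rho/(\rho-s)$. We apply Lemmas 2.1 and 2.2 on each coset $m\bar N$ and integrate over $M$. This gives
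$$\int_S|F(x)|^2\,W_p(hx)^{2s}\,dx\le C\,\mathcal E(F)\qquad(h\in G,\ p\in\{\Delta,\Theta\}).\tag{3.1}$$

Second, since $\tau$ is admissible and $w$ is $(K\cap M)$-finite, there is a $\beta\in C_c^\infty(M)$ with $\tau(\beta)w=w$ (see [HC66, Theorem 1]). Therefore
$$F(gm)=\int_M\overline{\beta(m^{-1}m')}\,F(gm')\,dm'.$$
Put $F^\sharp(g)^2=\int_{D}|F(gm')|^2dm'$, where $D\subseteq M$ is a sufficiently large fixed compact set. For $Z\in\mathfrak m$ with $\|Z\|\le1$ we obtain
$$|F(g\exp Z)|\le CF^\sharp(g),\qquad|F(g\exp Z)-F(g)|\le C\|Z\|F^\sharp(g).\tag{3.2}$$

### 3.1. The main estimate

**Proposition 3.2.** *For every smooth vector $f$ and every $g\in G$, the function $F^g(x)=F(gx)$ satisfies*
$$\mathcal E(F^g)\le C(1+|\nu|)^2\,\mathcal E(F).$$

The idea is that $S$ and $gS$ are two sections, defined almost everywhere, of the projection $G\to G/AN$. At a given point they differ by an element of $AN$. The $A$-component cancels exactly because $\operatorname{Re}\nu=-s$. The $N$-component $n$ is harmless at scales below $|n|^{-1}$, and larger scales are controlled by the Hardy inequality.

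*Proof.* **Change of variables.** For almost every $x\in S$ we can write
$$gx=\tilde x\,n\,a_t\qquad(\tilde x\in S,\ n\in N,\ t\in\mathbb R).$$
The map $x\mapsto\tilde x$ is a diffeomorphism between open subsets of $S$ of full measure. It consists of the action of $g$ on the $\bar N$-coordinate and a left translation of the $M$-coordinate, so $d\tilde x=e^{-2\rho t}dx$.

Put $\tilde y=a_tya_{-t}$. Then $d\kappa(\tilde y)=e^{2st}d\kappa(y)$, and
$$F^g(x)=e^{-(\nu+\rho)t}F(\tilde x),\qquad F^g(xy)=e^{-(\nu+\rho)t}F(\tilde xn\tilde y).$$
Since $|e^{-(\nu+\rho)t}|^2=e^{2st-2\rho t}$, we get
$$|F^g(xy)-F^g(x)|^2\,d\kappa(y)\,dx=|F(\tilde xn\tilde y)-F(\tilde x)|^2\,d\kappa(\tilde y)\,d\tilde x.\tag{3.3}$$

From $g^{-1}\tilde x=xa_{-t}n^{-1}$ we read off that $\varpi(g^{-1}\tilde x)=|n|=e^t\varpi(gx)$. Hence $\varpi(gx)|y|=|n||\tilde y|$. Moreover, by Lemma 2.3 and (3.1),
$$J:=\int_S|F^g(x)|^2\varpi(gx)^{2s}dx=\int_S|F(\tilde x)|^2\varpi(g^{-1}\tilde x)^{2s}d\tilde x\le C\,\mathcal E(F).\tag{3.4}$$
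We split the integral $\mathcal E(F^g)$ into two regions, with $c$ as in Lemma 1.3.

**The region $\varpi(gx)|y|>c/2$.** Bound the integrand by $2|F^g(x)|^2+2|F^g(xy)|^2$. By (1.2), the first term contributes at most $CJ$. In the second term substitute $z=xy$. By (1.4), the region is contained in $\{\varpi(gz)|y|>c/4\}$. So this term also contributes at most $CJ$.

**The region $\varpi(gx)|y|\le c/2$.** We use (3.3) and drop the tildes. Thus $n$ is a function of $x$ with $|n|=\varpi(g^{-1}x)$, and we must estimate
$$\int_S\int_{|n||y|\le c/2}|F(xny)-F(x)|^2\,d\kappa(y)\,dx .$$
Write $ny=y'\exp(Z)a_{t'}n'$ as in Lemma 1.3. Then $F(xny)=e^{-(\nu+\rho)t'}F(xy'\exp Z)$, and (3.2) gives
$$|F(xny)-F(x)|\le|F(xy')-F(x)|+C(1+|\nu|)\,|n||y'|\,F^\sharp(xy').$$
For fixed $x$, the map $y\mapsto y'$ is injective and $d\kappa(y)\le C\,d\kappa(y')$. So the first term contributes at most $C\mathcal E(F)$.

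For the second term put $z=xy'$. Since $|n||y'|\le c$, (1.3) shows that $\varpi(g^{-1}z)$ lies between $|n|/2$ and $2|n|$. Apart from the factor $C(1+|\nu|)^2$, the contribution of this term is therefore at most
$$\int_SF^\sharp(z)^2\,\varpi(g^{-1}z)^2\int_{\varpi(g^{-1}z)|y'|\le2c}|y'|^2\,d\kappa(y')\,dz\le C\int_SF^\sharp(z)^2\,\varpi(g^{-1}z)^{2s}dz .$$
The last integral is at most $CJ$, because $dz$ is right $M$-invariant and $\varpi(h)\le C\varpi(hm')$ for $m'\in D$. Now (3.4) completes the proof. ∎

### 3.2. Finiteness on $K$-finite vectors

The decay of the matrix coefficients of $\tau$ is used only in the next lemma.

**Lemma 3.3.** *If $s<s(\tau)$ and $f$ is $K$-finite, then $\mathcal E(F)<\infty$.*

*Proof.* For $v\in\mathcal H_\tau$ put
$$\|v\|_s^2=\int_M|\langle v,\tau(m)w\rangle|^2\|m\|^{2s}dm.$$
Then $\|\tau(m)v\|_s\le\|m\|^s\|v\|_s$. The set $f(K)$ lies in a finite-dimensional space of $(K\cap M)$-finite vectors, so $g\mapsto\|f(g)\|_s$ is locally bounded on $G$. The same holds for $X_if(g)=-(d\pi_\nu(\operatorname{Ad}(g)X_i)f)(g)$, since $d\pi_\nu(\mathfrak g)f$ is a finite-dimensional space of $K$-finite vectors.

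By a partition of unity on $G/P$ and Proposition 3.2, it suffices to treat $f_1(g)=\chi(kg)f(kg)$. Here $k\in K$, and $\chi\in C^\infty(G/P)$ is supported in $k\bar NP/P$. The restriction of $f_1$ to $\bar N$ has compact support, and $\|f_1\|_s$ and $\|X_if_1\|_s$ are bounded there.

Put $\varphi_m(x)=\langle f_1(x),\tau(m)w\rangle$ for $x\in\bar N$. Then $F_1(xmy)=\varphi_m(x\,mym^{-1})$. Integration along horizontal paths gives
$$\int_{\bar N}|\varphi_m(xz)-\varphi_m(x)|^2dx\le\min\Big(4\|\varphi_m\|_2^2,\ |z|^2\sum_i\|X_i\varphi_m\|_2^2\Big).$$
Take $z=mym^{-1}$, so that $|z|\le\|m\||y|$, and split the $y$-integral at $|y|=\|m\|^{-1}$. By (1.2),
$$\mathcal E(F_1)\le C\int_M\|m\|^{2s}\Big(\|\varphi_m\|_2^2+\sum_i\|X_i\varphi_m\|_2^2\Big)dm=C\int_{\bar N}\Big(\|f_1\|_s^2+\sum_i\|X_if_1\|_s^2\Big)dx .$$
The right-hand side is finite. ∎

### 3.3. Dependence on the imaginary part

For a smooth vector $v$ in the compact picture, let $F_{v,\nu}$ be the associated scalar function at the parameter $\nu$.

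**Lemma 3.4.** *If $\nu$ and $\nu'$ have real part $-s$, then $\mathcal E(F_{v,\nu'})\le C(1+|\nu-\nu'|)^2\,\mathcal E(F_{v,\nu})$.*

*Proof.* We have $F_{v,\nu'}=\psi F$, where $F=F_{v,\nu}$ and $\psi=\Theta^{(\nu-\nu')/4\rho}$. The function $\psi$ has modulus one. By (2.1),
$$|\psi(xy)-\psi(x)|\le C(1+|\nu-\nu'|)\min\big(1,W_\Theta(x)|y|\big).$$
By (1.2), the square of this minimum has $\kappa$-integral $CW_\Theta(x)^{2s}$. The claim now follows from (3.1) and
$$|(\psi F)(xy)-(\psi F)(x)|\le|F(xy)-F(x)|+|\psi(xy)-\psi(x)|\,|F(x)|.\qquad∎$$

*Proof of Theorem 3.1.* Suppose $\mathcal E(F)=0$. Then $F$ is constant on each coset $m\bar N$. It is also in $L^q$ there, so $F=0$ on $S$. As $w$ is cyclic, $f=0$. The first assertion now follows from Proposition 3.2 and Lemma 3.3.

For smooth $v$ define the $K$-invariant Hilbert norm, possibly infinite,
$$\|v\|_*^2=\int_K\mathcal E(F_{\pi(k)v,-s})\,dk .$$
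By Proposition 3.2 it is equivalent to $\mathcal E(F_{v,-s})$. Applying Lemma 3.4, Proposition 3.2 and again Lemma 3.4, we obtain
$$\|\pi_\nu(g)v\|_*\le C(1+|\nu|)^3\|v\|_*\qquad(\operatorname{Re}\nu=-s).$$

The projection $\Pi_\Gamma$ is given by integration against a sum of characters of $K$. By Fubini's theorem and $K$-invariance, it is self-adjoint on the smooth vectors of finite $*$-norm. Hence it is a contraction for this norm.

Let $T$ be the positive definite $K$-equivariant operator on $V$ with $\|Tv\|=\|v\|_*$. For $v,v'\in V$ choose $\Gamma$ with $\Pi_\Gamma v'=v'$. Then
$$|\langle\pi_\nu(g)T^{-1}v,Tv'\rangle|\le\|\Pi_\Gamma\pi_\nu(g)T^{-1}v\|_*\,\|v'\|\le C(1+|\nu|)^3\|v\|\|v'\| .$$
Thus $-s\in\mathcal C(\tau)$, and $s\in\mathcal C(\tau)$ by symmetry. ∎

Theorem C follows from Theorem 3.1 and Lemma 1.1.

## 4. Analytic continuation of the tempered series

We return to a connected semisimple group $G$ with finite center.

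### 4.1. Arbitrary parabolic subgroups

*Proof of Theorem A.* For each $i$ let $P_i=M_iA_iN_i$ be the parabolic subgroup containing $P$ with $\mathfrak a_i=\ker\alpha_i$. Then $P\cap M_i$ is a maximal parabolic subgroup of $M_i$. Its grading element $H_i$ spans $\mathfrak a\cap\mathfrak m_i$ and satisfies $\alpha_i(H_i)=1$. Let $s_i(\tau)$ be the number $s(\tau)$ formed in $M_i$.

By Theorem 3.1 and Lemma 1.2, we have $x\alpha_i\in\mathcal C(\tau)$ for $|x|<\min(\frac12,s_i(\tau))$. By convexity,
$$\sum_i\frac{|x_i|}{\min(\frac12,s_i(\tau))}<1\quad\Longrightarrow\quad\sum_ix_i\alpha_i\in\mathcal C(\tau).$$
There are finitely many conjugacy classes of parabolic subgroups. So by Lemma A.1 all denominators are bounded below by some $\varepsilon>0$ depending only on $G$. Lemma 1.1 now gives all assertions. ∎

### 4.2. Representations with $L^p$ matrix coefficients

*Proof of Theorem B.* The $\alpha_i$ form a basis of $\mathfrak a^*$. Hence there is an $\varepsilon'>0$, depending only on $G$, such that $I(\tau,\nu)$ is uniformly bounded for $|\operatorname{Re}\nu|<\varepsilon'$.

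Subquotients of such a module are uniformly bounded as well. Indeed, in an admissible Hilbert representation the closure of a $(\mathfrak g,K)$-submodule is $G$-invariant and has the same $K$-finite vectors.

Let $\pi$ be irreducible and admissible. By the Langlands classification [Wal88, Chapter 5], $\pi$ is the Langlands quotient of some $\operatorname{Ind}_{P'}^G(\sigma\otimes e^{\nu'}\otimes1)$. Here $\sigma$ is irreducible and tempered, $\operatorname{Re}\nu'$ is strictly dominant, and $P'=G$ is allowed. The representation $\sigma$ is a direct summand of a representation unitarily induced from a discrete series. By induction in stages, $\pi$ is a subquotient of some $I(\tau,\nu)$ with $|\operatorname{Re}\nu|=|\operatorname{Re}\nu'|$.

If the $K$-finite matrix coefficients of $\pi$ lie in $L^p(G)$, Lemma A.2 gives
$$|\operatorname{Re}\nu'|\le(1-2/p)|\rho_0|,$$
where $\rho_0$ belongs to a minimal parabolic subgroup. It remains to choose $p_G>2$ with $(1-2/p_G)|\rho_0|<\varepsilon'$. ∎

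### 4.3. Application: Hermitian Lie groups

Let $G$ be a linear simple Hermitian Lie group with $\mathfrak g\not\simeq\mathfrak{sl}(2,\mathbb R)$, and let $P$ be its Heisenberg parabolic subgroup. Our normalization of $\nu$ agrees with that of [FWZ22]. The group $M$ has a compact Cartan subgroup, and hence a discrete series.

**Corollary 4.1.** *For every discrete series representation $\tau$ of $M$, the representation $I(\tau,\nu)$ is uniformly bounded for $|\operatorname{Re}\nu|<\frac12$.*

*Proof.* We show that $s(\tau)\ge1$, which is clear if $M$ is compact. Otherwise a maximal split abelian subspace of $\mathfrak m$ is spanned by the coroots $h_1,\dots,h_k$ of strongly orthogonal real roots. The closed chamber consists of the elements $Y=\sum t_jh_j$ with $t_1\ge\dots\ge t_k\ge0$. The non-zero weights on $\mathfrak n_1$ are $\pm t_j$, so $\|\exp Y\|=e^{t_1}$.

Let $\zeta$ be a leading exponent of $\tau$, as in Appendix A. Since $M$ is linear, the infinitesimal character of $\tau$ is integral. By (F1) and (F2), each $\zeta(h_1+\dots+h_j)$ is then a negative integer. Hence $\zeta(Y)\le-t_1$. The integral defining $s(\tau)$ is thus dominated by the integral over the chamber of $e^{-2(1-s)t_1}$ times a polynomial. This converges for $s<1$. ∎

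In this case one may take $|(v,t)|=(t^2+|v|^4)^{1/4}$. The kernel in Theorem C then becomes $(t^2+|m^{-1}v|^4)^{(\operatorname{Re}\nu-\rho)/2}$, the $m$-conjugate of the rank one Knapp–Stein kernel.

## Appendix A. Asymptotics of matrix coefficients

Let $L$ be a group in Harish-Chandra's class with compact center. Let $\mathfrak a_0$ be a maximal split abelian subspace, with closed positive chamber $\mathfrak a_0^+$ and half sum of positive roots $\rho_0$. An irreducible admissible representation of $L$ has a finite set of normalized leading exponents $\zeta\in(\mathfrak a_0^{\mathbb C})^*$ with the following properties [CM82].

**(F1)** Each $\zeta$ is the restriction to $\mathfrak a_0$ of a representative of the infinitesimal character. At $\exp Y$, $Y\in\mathfrak a_0^+$, every $K$-finite matrix coefficient is
$$O\big((1+|Y|)^d\max_\zeta e^{\operatorname{Re}(\zeta-\rho_0)(Y)}\big)\quad\text{for some }d.$$

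**(F2)** All $K$-finite matrix coefficients lie in $L^p(L)$ if and only if $\operatorname{Re}\zeta(Y)<(1-\frac2p)\rho_0(Y)$ for all $\zeta$ and all $0\ne Y\in\mathfrak a_0^+$.

The two lemmas below are standard consequences. Finer forms of the first go back to Trombi and Varadarajan [TV72].

**Lemma A.1.** *For a maximal parabolic subgroup $P=MAN$, the numbers $s(\tau)$ have a positive lower bound as $\tau$ runs through the discrete series of $M$.*

*Proof.* Apply the facts above to $L=M$. Let $\Lambda$ be the Harish-Chandra parameter of $\tau$. After adding a half sum of roots, $\Lambda$ is the differential of a character of a compact Cartan subgroup of $M^0$ [HC66]. The derived group of $M^0$ has finite center. So the values of $\Lambda$ on coroots are rational, with denominators bounded in terms of $M$.

Let $Y_1,\dots,Y_k$ be the basis of $\mathfrak a_0$ dual to the simple restricted roots. These vectors are rational combinations of coroots. By (F1) there is an integer $n_0$, independent of $\tau$, with $\zeta(Y_j)\in n_0^{-1}\mathbb Z$. By (F2) with $p=2$ we get $\zeta(Y_j)\le-1/n_0$. Hence $\zeta(Y)\le-\delta|Y|$ on $\mathfrak a_0^+$, with $\delta>0$ independent of $\tau$.

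In Cartan coordinates the Haar density is $O(e^{2\rho_0(Y)})$, and $\|k\exp(Y)k'\|\le e^{b|Y|}$ for a fixed $b>0$. So (F1) gives $s(\tau)\ge\delta/b$. ∎

**Lemma A.2.** *If the Langlands quotient with parameter $\nu'$ has its $K$-finite matrix coefficients in $L^p(G)$, $p\ge2$, then $|\operatorname{Re}\nu'|\le(1-\frac2p)|\rho_0|$.*

*Proof.* We may assume that $P'$ is standard and proper. Let $Y\in\mathfrak a'$ be dual to $\operatorname{Re}\nu'$. It lies in the open positive chamber of $\mathfrak a'$. By Langlands' limit formula [Wal88, §5.3], some $K$-finite matrix coefficient at $\exp tY$ is asymptotic to a non-zero multiple of $e^{t(\nu'-\rho_0)(Y)}$ as $t\to\infty$. Then (F1) and (F2) give
$$|\operatorname{Re}\nu'|^2\le\max_\zeta\operatorname{Re}\zeta(Y)\le\Big(1-\frac2p\Big)|\rho_0|\,|\operatorname{Re}\nu'| .\qquad∎$$
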